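# Quantum Cohomology of Resolutions, Contractions and Flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to every complex projective variety a quantum connection which splits off, after a change of variables, from the quantum connection of each of its resolutions. It follows that the quantum cohomology of a projective manifold contains that of any manifold obtained from it by a birational morphism or by a flip. No torus action, convexity or local model is assumed. We deduce that every flip of projective manifolds lowers the total Betti number, and that the flipped Hodge structure is a summand of the original one up to Tate twists.

## 1. Introduction

The mirror principle of Lian, Liu and Yau [LLY1][LLY2] computes a generating function of rational curves from a simpler one by a change of variables. In [LLY2] it is proved for admissible balloon manifolds. The authors propose there to treat singular targets by resolving them (Example 5 of Section 2.4, and Section 9.1). This raises the question of how curve counts depend on the resolution, and more generally how they change under a birational contraction or a flip.

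Let $Z$ be a complex projective variety with arbitrary singularities. A *resolution* of $Z$ is a birational morphism $X\to Z$ from a projective manifold. We record the genus 0 invariants of $X$ in its big quantum connection, and prove the following.

**Main Theorem.** *The quantum connection of a resolution $X$ has a distinguished direct summand, its core, which up to a change of variables depends only on $Z$. If $Y$ is a resolution on which $K_Y$ is nef over $Z$, then the core is the whole quantum connection of $Y$. Hence, after a change of variables, the quantum connection of $Y$ is a direct summand of that of every other resolution.*

The precise statements are Theorems 5.1 and 5.2. They cover every birational morphism $X\to Y$ of projective manifolds (take $Z=Y$), and every flip $X\dashrightarrow Y$ of projective manifolds. The exceptional loci may be singular or reducible, and their fibres may jump in dimension. For a flip, we show that the complementary summand is never zero (Theorem 6.4).

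Decompositions of this kind are expected by analogy with the conjectures of Bondal–Orlov [BO] and Kawamata [Ka] on derived categories; see [Ir1]. They have been proved for transformations with an explicit model:

* toric transformations [AS][Ir1];
* standard flips and simple wall-crossings of GIT quotients, in varying generality [LLW][SS][GYY];
* blow-ups along smooth centres, by Iritani [Ir2], following earlier work of Bayer [Bay] on points.

Iritani's theorem is our main input. The idea of following spectral summands along a weak factorization is due to Katzarkov, Kontsevich, Pantev and Yu [KKPY]. That method expresses $X$ as $Y$ plus a *signed* sum of contributions from the centres. It leaves open the possibility that part of $Y$ is cancelled. What we add is a way of marking one summand which no centre can cancel.

We work formally and in genus 0. We do not reach an arbitrary birational map with $K_X\ge K_Y$, since we need the common contraction $Z$. See Section 7.

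### 1.1. Main Ideas

*Step 1. Contracted curves first.* Let $H$ be the pullback of an ample class on $Z$. We grade curve classes by their $H$-degree, recorded by a variable $T$. At $T=0$ only contracted curves are counted. We specialize all the other parameters to a generic point with values in a large field.

*Step 2. The core.* At $T=0$, quantum multiplication by $H$ is the cup product. So the class $H^n$, $n=\dim Z$, is an eigenvector of the Euler operator. Its generalized eigenspace extends uniquely to a summand of the full connection. This is the core.

*Step 3. Linking.* Under a blow-up, $H^n$ acts by zero on the summands coming from the centre, because the centre has dimension less than $n$. This locates the core inside Iritani's decomposition. The cores before and after the blow-up are then pullbacks of each other. The relation is symmetric, so it passes through blow-downs as well as blow-ups.

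*Step 4. Identifying the core.* If $K_Y$ is nef over $Z$, a degree count shows that the Euler operator of $Y$ has a single eigenvalue at $T=0$. The core of $Y$ is therefore everything.

## 2. Set-up

### 2.1. The quantum connection

Fix an irreducible projective variety $Z$ of dimension $n\geq 1$, and an ample Cartier divisor on it. On a resolution $\pi:X\to Z$ we write $H$ for the pullback of its class. Then $H$ is nef and $H^n\ne0$. Curve classes are taken in $H_2(X,\mathbf Z)/\text{torsion}$. An effective class $\beta$ is *contracted* if $H\cdot\beta=0$.

We let a group $G$ act on all cohomology groups, and allow two choices.

1. $G=\{\pm1\}$, acting by parity.
2. $G$ is the Hodge group of the finitely many varieties under discussion. This is the smallest $\mathbf Q$-algebraic group whose real points contain the circle acting on $H^{p,q}$ by $w^{p-q}$. It is reductive.

The second choice is needed only in Corollary 6.2. In both cases Gromov–Witten invariants are $G$-invariant. Put $B_X=H^*(X,\mathbf C)^G$. This is the even cohomology in the first case, and the span of the Hodge classes in the second.

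Choose a homogeneous basis $\gamma_0=1,\gamma_1,\dots$ of $B_X$, and write $\tau=\sum\tau^i\gamma_i$. Let $\tau_2$ be the $H^2$-component of $\tau$, and let $\tau'$ be the list of the other coordinates, including $\tau^0$. The quantum product on $H^*(X)$ and the Euler class are given by
$$(a\star a',a'')=\sum_{\beta,k}\frac{Q^\beta}{k!}\langle a,a',a'',\tau,\dots,\tau\rangle_{0,k+3,\beta},\qquad 
E=c_1(X)+\sum_i\Big(1-\frac{\deg\gamma_i}2\Big)\tau^i\gamma_i .$$
Let $\mu=\frac12(\deg-n)$, and let $\partial_H$ be the derivation $Q^\beta\mapsto (H\cdot\beta)Q^\beta$. The quantum connection consists of the commuting operators
$$\nabla_i=\frac{\partial}{\partial\tau^i}+\frac1z\,\gamma_i\star,\qquad 
\nabla_H=\partial_H+\frac1z\,H\star,\qquad 
\nabla_z=z\frac{\partial}{\partial z}-\frac1z\,E\star+\mu. \tag{2.1}$$
It preserves the pairing $\int_X a(-z)\,a'(z)$.

### 2.2. Generic points

Give $Q^\beta$ the weight $c_1(X)\cdot\beta$, and $\tau^i$ the weight $1-\frac12\deg\gamma_i$. Let $\mathcal O_{X,d}$ be the span of the weighted homogeneous series
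$$\sum_{H\cdot\beta=d}Q^\beta e^{\beta\cdot\tau_2}\,p_\beta(\tau'),\qquad \beta\text{ effective},\quad p_\beta\text{ a polynomial}.$$
Put $\mathcal O_X=\bigoplus_d\mathcal O_{X,d}$ and $\widehat{\mathcal O}_X=\prod_d\mathcal O_{X,d}$. These are integral domains, and each $\mathcal O_{X,d}$ is stable under the $\partial/\partial\tau^i$. By the string, divisor and dimension axioms, the coefficients of (2.1) lie in $\widehat{\mathcal O}_X$.

**Definition 2.1.** *A generic point for $X$ is an injective $\mathbf C$-algebra homomorphism $b:\mathcal O_X\to\mathbf K$ into an algebraically closed field.*

Let $s=(s^i)$ be coordinates on a second copy of $B_X$. A generic point defines a Taylor expansion
$$\hat b:\widehat{\mathcal O}_X\to\mathbf K[[T,s]],\qquad 
\hat b\Big(\sum_d a_d\Big)=\sum_{d,I}b(\partial^Ia_d)\,\frac{T^ds^I}{I!}. \tag{2.2}$$
This is a ring homomorphism. It is injective, as one sees by putting $s=0$. It carries $\partial/\partial\tau^i$ to $\partial/\partial s^i$, and $\partial_H$ to $T\partial_T$.

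By a *connection* over $R=\mathbf K[[T,s]]$ we mean a free $R[[z]]$-module $\mathcal M$ of finite rank, with commuting operators $\nabla_z$ and $\nabla_\xi$ for $\xi=T\partial_T,\ \partial/\partial s^i$. These satisfy the Leibniz rule and have at most a simple pole at $z=0$. We also require a compatible action of $G$ and a flat pairing as above. Applying $\hat b$ to (2.1) gives a connection $\mathcal M_b(X)$. Curves of every degree contribute to it.

The *fibre* of a connection is $\mathcal M/(z,T,s)\mathcal M$. It carries the two linear operators
$$U=-z\nabla_z,\qquad h=z\nabla_{T\partial_T}.$$
For $\mathcal M_b(X)$ these are $E\star$ and $H\star$, computed with contracted curves only and evaluated at $b$.

A *mirror map* is a substitution $s'=\varphi(T,s)$ by power series without constant term. Here $s'$ may have a different number of components from $s$, and $T$ is left unchanged. A connection over $\mathbf K[[T,s']]$ pulls back along $\varphi$ by the chain rule. Pullback does not change the fibre or the operators $U$ and $h$.

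### 2.3. Blow-ups

We quote two theorems. Let $X$ be a resolution. Let $f:\tilde X\to X$ be the blow-up along a connected smooth subvariety $\iota:C\to X$ of codimension $r\ge2$, with normal bundle $N_C$ and exceptional divisor $F$. Put
$$\Lambda=\mathbf C((q^{-1/(2r-2)}))[[Q,\tilde\tau]].$$
Here $Q$ stands for the Novikov variables of $X$, and $\tilde\tau$ for the coordinates on $B_{\tilde X}$. The Novikov variables of $\tilde X$ and $C$ are sent to $\Lambda$ by
$$\tilde Q^\beta\mapsto Q^{f_*\beta}q^{-F\cdot\beta},\qquad 
Q_C^\beta\mapsto Q^{\iota_*\beta}q^{-c_1(N_C)\cdot\beta/(r-1)}. \tag{2.3}$$
On $C$ we use (2.1) with $\iota^*H$ in place of $H$, and $\dim C$ in place of $n$.

**Theorem 2.2** (Iritani [Ir2, Theorems 1.1 and 5.18]). *There are elements $\tau\in B_X\otimes\Lambda$ and $\varsigma_0,\dots,\varsigma_{r-2}\in B_C\otimes\Lambda$, and a $G$-equivariant $\Lambda[[z]]$-linear isomorphism*
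$$\Psi:H^*(\tilde X)\otimes\Lambda[[z]]\longrightarrow\big(H^*(X)\oplus H^*(C)^{\oplus(r-1)}\big)\otimes\Lambda[[z]],$$
*with the following properties.*

*(a) At $Q=\tilde\tau=0$, the $H^2$-components of $\tau$ and of the $\varsigma_j$ do not depend on $q$.*

*(b) At $Q=\tilde\tau=0$, the Jacobian of $(\tau,\varsigma_0,\dots,\varsigma_{r-2})$ with respect to $\tilde\tau$ is invertible.*

*(c) $\Psi$ identifies the quantum connection and pairing of $\tilde X$ with the direct sum of those of $X$, pulled back by $\tau$, and those of $C$, pulled back by the $\varsigma_j$.*

Property (a), with the string and divisor equations, makes the pullbacks well defined. For $G=\{\pm1\}$ this is the cited theorem with the odd coordinates set to zero. Equivariance for the Hodge group is proved in [Ir3]; see also [KKPY].

**Theorem 2.3** (Weak factorization [AKMW][Wł]). *A birational map $X\dashrightarrow Y$ of projective manifolds factors through projective manifolds $X=X_0,X_1,\dots,X_l=Y$, where for each $i$ one of $X_{i-1},X_i$ is the blow-up of the other along a connected smooth centre. Moreover, for each $i$, one of the induced maps $X_i\dashrightarrow X$, $X_i\dashrightarrow Y$ is a morphism.*

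By the last assertion, if $X$ and $Y$ are resolutions of $Z$, then so are all the $X_i$. The blow-ups are then maps over $Z$.

## 3. The Core

The first lemma is the classical formal splitting of a connection by its leading eigenvalues. We include the proof because we need its uniqueness statement.

**Lemma 3.1.** *Let $\mathcal M$ be a connection and $u\in\mathbf K$. There is a unique decomposition $\mathcal M=\mathcal M^u\oplus\mathcal M'$ into free submodules stable under $z\nabla_z$, such that $U-u$ is nilpotent on the fibre of $\mathcal M^u$ and invertible on the fibre of $\mathcal M'$. It is an orthogonal decomposition of connections. It is compatible with isomorphisms, direct sums, mirror maps and extensions of $\mathbf K$.*

*Proof.* Write $\delta=z\nabla_z=z^2\partial_z+A_0+zA_1+\cdots$ in a basis. By Hensel's lemma we may assume that $A_0$ has two diagonal blocks, whose reductions are the two parts of $-U$. These reductions have no common eigenvalue, so $\operatorname{ad}A_0$ is invertible on off-diagonal blocks. For $k=1,2,\dots$ in turn, a gauge transformation $1+z^kY_k$ removes the off-diagonal part of $A_k$ without changing the lower terms. This proves existence.

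Let $\Phi$ be an $R[[z]]$-linear map between two such modules whose operators $U$ have no common eigenvalue. Suppose that
$$\delta\Phi-\Phi\delta=cz\Phi \tag{3.1}$$
for a constant $c$. The lowest $z$-coefficient of $\Phi$ intertwines the two matrices $A_0$, so it is zero. Hence $\Phi=0$.

Taking $c=0$ gives uniqueness, and with it stability under $G$ and the stated compatibilities. Flatness gives $[\delta,z\nabla_\xi]=z\cdot z\nabla_\xi$. So the off-diagonal parts of $z\nabla_\xi$, which are linear, satisfy (3.1) with $c=1$ and vanish. Finally, $A_0$ is self-adjoint. The same argument, applied to the lowest $z$-coefficient of the pairing between the two summands, shows that they are orthogonal. $\square$

**Lemma 3.2.** *On the fibre of $\mathcal M_b(X)$, the operator $h$ is the cup product by $H$. The image of $h^n$ is the line $H^{2n}(X)\otimes\mathbf K$, and $U$ acts on this line by $b(\tau^0)$.*

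*Proof.* By the divisor equation, a nonzero contracted class contributes nothing to $H\star$. This gives the first assertion. The second follows from $H^n\neq0$. For the third, we have at $T=0$
$$E\star H^n=E\star H^{\star n}=H^{\star n}\star E=H^n\cup E=\tau^0H^n.\qquad\square$$

**Definition 3.3.** *The core of $X$ over $Z$, at a generic point $b$, is the connection $\mathcal C_b(X)=\mathcal M_b(X)^{b(\tau^0)}$.*

The rank of the core is the multiplicity of $\tau^0$ as an eigenvalue of $E\star$, computed with contracted curves only. It depends neither on $b$ nor on the ample divisor chosen on $Z$.

**Lemma 3.4.** *Suppose that $K_X\cdot\beta\ge0$ for every contracted class $\beta$ which has a nonzero genus 0 invariant. Then*
$$U=b(\tau^0)+c_1(X)\cup{}+V,$$
*where $V$ raises cohomological degree by at least 2. In particular $\mathcal C_b(X)=\mathcal M_b(X)$. If $K_X\cdot\beta>0$ for all such $\beta\ne0$, then $V$ raises degree by at least 4.*

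*Proof.* We have $E-\tau^0=c_1(X)+E'$ with $E'\in H^{\ge4}$. The contribution of $\beta=0$ is the cup product by this class.

Let $\beta\neq0$. By the string and divisor equations we need only consider insertions $\gamma_{i_1},\dots,\gamma_{i_k}$ of degree at least 4. By the dimension axiom, such a term of $a\star$ changes degree by
$$\deg a+2K_X\cdot\beta+\sum_j(\deg\gamma_{i_j}-2).$$
For the components $a$ of $E-\tau^0$, this is at least $2+2K_X\cdot\beta$. $\square$

## 4. Linking

We borrow the word "linked" from [LLY2], with a different meaning.

**Definition 4.1.** *Two connections are linked if each is isomorphic to the pullback of the other by a mirror map.*

This is an equivalence relation, and it persists when $\mathbf K$ is enlarged.

We keep the notation of Section 2.3. Let $\Lambda_d\subset\Lambda$ consist of the series all of whose monomials $Q^\beta$ have $H\cdot\beta=d$. Then $\Lambda=\prod_d\Lambda_d$, and $\Lambda^+=\bigoplus_d\Lambda_d$ is an integral domain. Let $\tau_{(0)}$ be the $\Lambda_0$-part of the element $\tau$ of Theorem 2.2.

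**Lemma 4.2.** *The substitution (2.3) defines an injective homomorphism $\tilde\rho:\mathcal O_{\tilde X}\to\Lambda^+$. The substitution of $\tau_{(0)}$ defines an injective homomorphism $\rho:\mathcal O_X\to\Lambda^+$. Both preserve $H$-degree.*

*Proof.* A class $\beta$ on $\tilde X$ is determined by $f_*\beta$ and $F\cdot\beta$. Moreover $c_1(\tilde X)=f^*c_1(X)-(r-1)F$. So in a weighted homogeneous series, a given monomial in $Q$ and $\tilde\tau$ occurs with at most one power of $q$. Thus $\tilde\rho$ is well defined. It is injective because distinct monomials have distinct images.

The map $\rho$ is well defined by Theorem 2.2(a). Let $a=\sum Q^\beta e^{\beta\cdot\tau_2}p_\beta(\tau')$ be nonzero. Among the $\beta$ with $p_\beta\neq0$, choose one of least degree with respect to an ample class of $X$. Put $\theta=\tau|_{Q=0}$. The coefficient of $Q^\beta$ in $\rho(a)$ is $e^{\beta\cdot\theta_2}p_\beta(\theta')$. By Theorem 2.2(b) the components of $\theta$ have independent differentials, so they are algebraically independent. Hence this coefficient is nonzero. $\square$

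Now let $c:\Lambda^+\to\mathbf K$ be an injective $\mathbf C$-algebra homomorphism. Then
$$\tilde b=c\circ\tilde\rho,\qquad b=c\circ\rho \tag{4.1}$$
are generic points for $\tilde X$ and $X$. Formula (2.2) defines $\hat c:\Lambda\to\mathbf K[[T,\tilde s]]$, and we get a mirror map
$$\psi=\hat c(\tau)-c(\tau_{(0)}).$$

**Lemma 4.3.** *For $a\in\widehat{\mathcal O}_X$ we have $\hat c\big(a(Q,\tau)\big)=\hat b(a)\big(T,\psi(T,\tilde s)\big)$.*

*Proof.* We may assume $a\in\mathcal O_{X,d}$. Put $\psi_0=\hat c(\tau_{(0)})-c(\tau_{(0)})$, a series in $\tilde s$ alone. The two series $\hat c(\rho(a))$ and $\hat b(a)(T,\psi_0)$ agree at $\tilde s=0$. If $\Theta(a)$ denotes either one, the chain rule gives
$$\frac{\partial\Theta(a)}{\partial\tilde s^j}=\sum_i\frac{\partial\psi_0^i}{\partial\tilde s^j}\,\Theta\Big(\frac{\partial a}{\partial\tau^i}\Big).$$
By induction on the order of differentiation, the two series are equal for every $a$.

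The difference $\tau-\tau_{(0)}$ has positive $H$-degree, so Taylor's formula
$$a(Q,\tau)=\sum_I\rho(\partial^Ia)\,\frac{(\tau-\tau_{(0)})^I}{I!}$$
converges. Apply $\hat c$, and use $\psi=\psi_0+\hat c(\tau-\tau_{(0)})$. $\square$

**Theorem 4.4.** *Suppose a generic point is given for one of $X$ and $\tilde X$. After enlarging $\mathbf K$, there is a generic point for the other such that the two cores are linked.*

*Proof.* By Lemma 4.2, the given point is an embedding of a subring of the domain $\Lambda^+$. After enlarging $\mathbf K$, it extends to an embedding $c$ of $\Lambda^+$. Define $\tilde b$ and $b$ by (4.1). Applying $\hat c$ to $\Psi$ and using Lemma 4.3, we obtain an isomorphism of connections
$$\mathcal M_{\tilde b}(\tilde X)\cong\psi^*\mathcal M_b(X)\oplus\mathcal E_0\oplus\cdots\oplus\mathcal E_{r-2}, \tag{4.2}$$
where $\mathcal E_j$ comes from $C$ through $\varsigma_j$.

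We first compute $h$ on the fibre of $\mathcal E_j$. It is the $H$-degree zero part of quantum multiplication by $\iota^*H+\partial_H\varsigma_j$. The second term has positive $H$-degree, and the first acts by cup product as in Lemma 3.2. Since $\dim C<n$, we get $h^n=0$ on this fibre.

So (4.2) carries the image of $h^n$ for $\tilde X$ onto the image of $h^n$ for $X$. Comparing the eigenvalues of $U$ on these two lines, Lemma 3.2 gives
$$\tilde b(\tilde\tau^0)=b(\tau^0)=:u.$$

Next we show that $u$ is not an eigenvalue of $U$ on $\mathcal E_j$. Let $U_j$ be the $\Lambda_0$-part of the Euler operator of $C$ at $\varsigma_j$. We must show that $c$ does not kill
$$\Delta_j=\det\big(U_j-\tau^0_{(0)}\big)\in\Lambda_0 .$$
A nonzero effective class on $C$ has nonzero image in $X$. So at $Q=0$ the quantum product of $C$ is the cup product, and $\Delta_j|_{Q=0}$ is a power of $(\varsigma_j^0-\tau^0)|_{Q=0}$. This is nonzero by Theorem 2.2(b). As $c$ is injective, $c(\Delta_j)\ne0$.

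By Lemma 3.1, the isomorphism (4.2) therefore restricts to
$$\mathcal C_{\tilde b}(\tilde X)\cong\psi^*\mathcal C_b(X). \tag{4.3}$$

Finally, the Jacobian $\partial\psi/\partial\tilde s$ at the origin is $c(\partial\tau_{(0)}/\partial\tilde\tau)$. By Theorem 2.2(b) and the injectivity of $c$, it has rank $\dim B_X$. The formal implicit function theorem gives a mirror map $\sigma$ with $\psi(T,\sigma(T,s))=s$. Pulling back (4.3) by $\sigma$ yields $\mathcal C_b(X)\cong\sigma^*\mathcal C_{\tilde b}(\tilde X)$. $\square$

## 5. Mirror Transformations

**Theorem 5.1.** *Let $X$ and $Y$ be resolutions of $Z$, and let $b$ be a generic point for $X$. After enlarging $\mathbf K$, there is a generic point $b'$ for $Y$ such that $\mathcal C_b(X)$ and $\mathcal C_{b'}(Y)$ are linked.*

*Proof.* Join $X$ to $Y$ by Theorem 2.3, and apply Theorem 4.4 at each step. $\square$

We may therefore speak of *the core of $Z$*.

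**Theorem 5.2.** *Let $X$ and $Y$ be resolutions of $Z$, with $K_Y$ nef over $Z$. Let $b$ be a generic point for $X$. After enlarging $\mathbf K$, there are a generic point $b'$ for $Y$, a mirror map $\varphi$, and an orthogonal decomposition of connections*
$$\mathcal M_b(X)\cong\varphi^*\mathcal M_{b'}(Y)\oplus\mathcal N \tag{5.1}$$
*with the following properties.*

*(i) The first summand is the core of $X$.*

*(ii) The differential $\partial\varphi/\partial s$ is a surjective ring homomorphism from $(B_X\otimes\mathbf K[[T,s]],\star)$ onto $B_Y\otimes\mathbf K[[T,s]]$ with the pulled back quantum product of $Y$. It identifies the latter with a direct factor of the former.*

*(iii) Suppose $K_Y$ is ample over $Z$. Then $\mathcal M_{b'}(Y)$ is obtained from the quantum connection of $Y$ by a substitution*
$$Q^\beta e^{\beta\cdot\tau_2}\mapsto\chi(\beta)\,T^{H\cdot\beta}e^{\beta\cdot s'_2},\qquad \tau^i\mapsto t^i+s'^{\,i}\quad(\deg\gamma_i\neq2),$$
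*where $\chi$ is a $\mathbf K^\times$-valued character of the effective classes and $t^i\in\mathbf K$. Only finitely many classes $\beta$ contribute to each power of $T$.*

*Proof.* By Lemma 3.4, $\mathcal C_{b'}(Y)=\mathcal M_{b'}(Y)$ for every $b'$. Theorem 5.1 and Lemma 3.1 give (5.1) and (i).

For (ii), call the two rings $A$ and $A'$. They are the $G$-invariant parts of $\mathcal M_b(X)/z$ and $\varphi^*\mathcal M_{b'}(Y)/z$. The projection onto the core commutes with the operators $z\nabla_i$, which act on $A$ by $\gamma_i\star$. So on $A$ it is multiplication by an idempotent $e$.

Put $j=\partial\varphi/\partial s:A\to A'$. Reducing (5.1) modulo $z$ gives a linear isomorphism $\vartheta:eA\to A'$ with
$$\vartheta(a\star x)=j(a)\star\vartheta(x).$$
Let $v=\vartheta(e)$. Then $A'=j(A)\star v$, so $v$ is a unit, and $j(a)=\vartheta(a\star e)\star v^{-1}$. Thus $j$ is surjective with kernel $(1-e)A$. It is multiplicative, because $j(a\star a')\star v=j(a)\star j(a')\star v$.

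For (iii), choose $m$ with $K_Y+mH$ ample. If $\beta$ contributes to a structure constant, the dimension axiom gives $K_Y\cdot\beta\le n$. So if $H\cdot\beta=d$, then $(K_Y+mH)\cdot\beta\le n+md$, which leaves finitely many $\beta$. Hence the part of $H$-degree $d$ of each structure constant is a polynomial in the $Q^\beta e^{\beta\cdot\tau_2}$ and $\tau'$. Take $\chi(\beta)=b'(Q^\beta e^{\beta\cdot\tau_2})$ and $t^i=b'(\tau^i)$ in (2.2). $\square$

**Remark 5.3.** If $Y$ has contracted curves with $K_Y\cdot\beta=0$, infinitely many classes can contribute to one power of $T$. The point $b'$ is then a formal substitute for analytic continuation in those classes. For birational morphisms and flips, (iii) applies and no such continuation is involved.

## 6. Applications

### 6.1. Birational morphisms and flips

A *flip* of projective manifolds is a diagram $X\to Z\leftarrow Y$ of small birational contractions, with $-K_X$ and $K_Y$ ample over $Z$.

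**Corollary 6.1.** *Let $X\to Y$ be a birational morphism of projective manifolds, or let $X\dashrightarrow Y$ be a flip of projective manifolds. Then the quantum connection of $Y$ is a direct summand of that of $X$, in the sense of Theorem 5.2(i)–(iii).*

*Proof.* In the first case take $Z=Y$. In both cases $K_Y$ is ample over $Z$. $\square$

In the next two corollaries, $X$ and $Y$ are any resolutions of $Z$ with $K_Y$ nef over $Z$. Besides the cases above, $Y$ may be a crepant resolution and $X$ an arbitrary one.

**Corollary 6.2.** *Up to Tate twists of its simple constituents, the Hodge structure $H^*(Y,\mathbf Q)$ is a direct summand of $H^*(X,\mathbf Q)$. In particular, for every $k$,*
$$\sum_{p-q=k}h^{p,q}(Y)\le\sum_{p-q=k}h^{p,q}(X).$$

*Proof.* Take $G$ to be the Hodge group. On fibres, (5.1) gives a $G$-equivariant injection $H^*(Y)\otimes\mathbf K\to H^*(X)\otimes\mathbf K$. The space of $G$-maps is defined over $\mathbf Q$, and injectivity is a Zariski open condition. So there is such an injection over $\mathbf Q$. It splits because $G$ is reductive. Two simple Hodge structures are isomorphic as $G$-modules exactly when they differ by a Tate twist. $\square$

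From now on $G=\{\pm1\}$.

**Corollary 6.3.** *If the even big quantum cohomology of $X$ is generically semisimple, then so is that of $Y$.*

*Proof.* Since $\hat b$ is injective, the ring $A$ in the proof of Theorem 5.2 has nonzero discriminant. So has its direct factor $A'$. The discriminant of $A'$ is the image of that of $Y$. $\square$

### 6.2. A flip always loses cohomology

Write $\beta(X)=\dim H^*(X)$ for the total Betti number. By Theorem 5.2, the rank of $\mathcal N$ is $\beta(X)-\beta(Y)$.

**Theorem 6.4.** *Let $X$ and $Y$ be resolutions of $Z$, with $-K_X$ and $K_Y$ ample over $Z$. Suppose that $X\to Z$ contracts a curve. Then $\beta(X)>\beta(Y)$, and some nonzero contracted class on $X$ has a nonzero genus 0 Gromov–Witten invariant. In particular this holds for every flip of projective manifolds.*

*Proof.* We assume $\mathcal N=0$, and show that $X$ and $Y$ then have the same Betti numbers. Afterwards we show that they do not.

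Reduce (5.1) modulo $T$ and $s$. On both sides $z\nabla_{T\partial_T}$ becomes the cup product by $H$. The operators $U$ have the same single eigenvalue $u$, which is the value of $\tau^0$ on each side. So for every $t\in\mathbf C$, the operators
$$\nabla^t=z\partial_z+\mu-\frac1z\,(U-u+tH)$$
for $X$ and for $Y$ are gauge equivalent over $\mathbf K[[z]]$. We adjoin $z^{1/2}$, so that $z^\mu$ is defined. If an operator $V$ raises degree by $2k$, then $z^\mu Vz^{-\mu}=z^kV$.

Consider $Y$ at $z=0$. By Lemma 3.4,
$$z^\mu\,\nabla^t_Y\,z^{-\mu}=z\partial_z-\big(c_1(Y)+tH\big)+O(z).$$
The residue is nilpotent, so the term $O(z)$ can be removed by a formal gauge transformation. Hence $\nabla^t_X$ is regular singular at $z=0$. Its monodromy there is unipotent, with the Jordan type of $c_1(Y)+tH$ acting on $H^*(Y)$.

Consider $X$ at $z=\infty$. The two-point descendant invariants give the standard fundamental solution $M=1+O(z^{-1})$ (see [Ir2, Section 2]). It satisfies
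$$M\circ\nabla_z=\big(z\partial_z+\mu-z^{-1}c_1(X)\big)\circ M,\qquad M\circ\nabla_H=(\partial_H+z^{-1}H)\circ M .$$
By the string and divisor equations, $M=e^{(\tau^0+\tau_2)/z}M'$, where the coefficients of $M'$ lie in $\widehat{\mathcal O}_X$. The part of $M'$ of $H$-degree zero commutes with $H$, by the second equation. Evaluated at $b$, it conjugates $\nabla^t_X$ to
$$z\partial_z+\mu-z^{-1}\big(c_1(X)+tH\big).$$
Conjugating further by $z^\mu$ gives $z\partial_z-(c_1(X)+tH)$. So at $z=\infty$ the monodromy is unipotent, with the Jordan type of $c_1(X)+tH$ acting on $H^*(X)$.

Now $\nabla_X^t$ is an algebraic connection on the punctured line, regular singular at both ends. Its coefficients lie in a finitely generated field, so we may regard it as a complex connection. Its monodromy can be computed at either end. Therefore $c_1(X)+tH$ and $c_1(Y)+tH$ have the same Jordan type, for every $t$.

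The first of these classes is ample for $t\gg0$, and the negative of the second is ample for $t\ll0$. The hard Lefschetz property is Zariski open in $t$, so for general $t$ both classes have it. The number of Jordan blocks of size $k+1$ is then $b_{n-k}-b_{n-k-2}$. Hence $X$ and $Y$ have the same Betti numbers.

For the contradiction we use the change of variables formula of motivic integration, in the manner of [Bat][Wa]. Choose a common resolution $g:W\to X$, $g':W\to Y$ and a simple normal crossing divisor $\bigcup F_i$ such that
$$K_W=g^*K_X+\sum a_iF_i=g'^*K_Y+\sum a_i'F_i,\qquad a_i,a_i'\ge0.$$
Put $D=g^*K_X-g'^*K_Y=\sum(a'_i-a_i)F_i$. Then $-D$ is nef over $X$, and $g_*D\ge0$. So $D\ge0$ by the negativity lemma [KM, Lemma 3.39]. A curve in $W$ dominating a contracted curve of $X$ has negative intersection with $D$, so $D\neq0$.

Let $P$ denote the virtual Poincaré polynomial, and $F_I^\circ$ the open strata of $W$. The formula of [Bat][DL] reads
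$$P(X;x)=\sum_IP(F_I^\circ;x)\prod_{i\in I}\frac{x^2-1}{x^{2a_i+2}-1},$$
and likewise for $Y$ with the $a_i'$. For $x\gg0$, each nonempty stratum has $P(F_I^\circ;x)>0$. Since $a_i\le a_i'$, with strict inequality for some $i$, we get $P(X;x)>P(Y;x)$. So the Betti numbers differ.

Thus $\mathcal N\neq0$. If all invariants of nonzero contracted classes vanished, Lemma 3.4 would give $\mathcal N=0$. $\square$

### 6.3. Singular targets

The rank of the core of $Z$ is at most the total Betti number of any resolution. It also has an intrinsic lower bound.

**Proposition 6.5.** *The projection onto the fibre of the core is injective on the intersection cohomology $IH^*(Z)\subset H^*(X)$.*

*Proof.* Consider the finite dimensional algebra
$$\mathcal A=\operatorname{Ext}^*(R\pi_*\mathbf C,R\pi_*\mathbf C)\cong H_*^{BM}(X\times_ZX).$$
It acts on $H^*(X)$ by correspondences [CG, Section 8.6]. For a contracted class, the first two evaluation maps take values in $X\times_ZX$. Pushing forward the virtual classes, we see that $U$ is the action of an element $\tilde U\in\mathcal A\otimes\mathbf K$. Its term with $\beta=0$ is the class $E$ on the diagonal.

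Restrict to a dense open set over which $\pi$ is an isomorphism, and take the part of degree zero. This gives a character $\epsilon:\mathcal A\to\mathbf C$. The terms of $\tilde U$ with $\beta\ne0$ are supported over the complement, so $\epsilon(\tilde U)=b(\tau^0)$. Let $e$ be the spectral idempotent of $\tilde U$ for this eigenvalue. Then $\epsilon(e)=1$, and $e$ acts on $H^*(X)\otimes\mathbf K$ as the projection onto the fibre of the core.

By the decomposition theorem [BBD], there is an idempotent $p\in\mathcal A$ projecting onto the summand $IC_Z$, and $\epsilon(p)=1$. The algebra $p\mathcal Ap=\operatorname{Ext}^*(IC_Z,IC_Z)$ is non-negatively graded, with degree zero part $\mathbf C$. Since $\epsilon(pep)=1$, the element $pep$ is invertible in $p\mathcal Ap\otimes\mathbf K$. Hence $e$ is injective on $pH^*(X)=IH^*(Z)$. $\square$

## 7. Generalizations and Concluding Remarks

### 7.1. Flips with singular target

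If a flip $X\to Z\leftarrow V$ has $V$ singular, the core of $Z$ is still a summand of the quantum connection of $X$. We have not identified it with the core of $V$. The degree count of Lemma 3.4 does not apply to a resolution of $V$, because the canonical class of such a resolution need not be nef over $Z$.

**Conjecture 7.1.** *Let $V\to Z$ be a birational morphism of projective varieties, where $V$ has canonical singularities and $K_V$ is nef over $Z$. Then the cores of $V$ and $Z$ have the same rank.*

Theorem 5.2 proves this when $V$ is smooth. The singular case is the obstacle to applying our method to a whole run of the minimal model program, or to a birational map with $K_X\geq K_Y$ and no common contraction.

### 7.2. Explicit formulas

For a concave sum of line bundles over a balloon manifold, the mirror principle of [LLY1][LLY2] computes invariants of curves in the zero section by hypergeometric series. When the zero section is contracted, these are the curves which define the core. For a general contraction we have proved that the mirror map $\varphi$ exists, but we have no closed formula for it. We have also said nothing about its convergence, or about higher genus.
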